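\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathcal G}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Random energy statistics in the $p$-spin models]{Bounded fluctuations and random energy statistics in the Ising $p$-spin models at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider mixed $p$-spin models with Ising spins and no external field. When there is no two-spin interaction, we prove that the variance of $\log Z_N$ at every temperature, and the variance of the ground state energy, are bounded uniformly in $N$. The bound on $\log Z_N$ persists in the presence of a subcritical Sherrington--Kirkpatrick component. Without that component we also find the limit laws. The standardised ground state energy converges to the Gumbel law, the heights of the valleys converge to a Poisson process, and the partition function is asymptotically stable. For even models the index of the stable law is the mass of the Parisi measure at the origin. The results cover the pure $p$-spin model for every $p\ge3$ and make no assumption on the pattern of replica symmetry breaking. They rest on Gaussian comparison inequalities applied to the law of the disorder given a Gibbs sample.
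\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, motivation and main results}

Let $\Sigma_N=\{-1,1\}^N$ and $R(\s,\tau)=N^{-1}\sum_i\s_i\tau_i$. Given $c_2,\dots,c_P\ge0$ with $\sum_pc_p^2=1$, the mixed $p$-spin Hamiltonian is
\begin{equation}\label{H}
H(\s)=\sum_{p=2}^P\frac{c_p}{N^{(p-1)/2}}\sum_{I\in\{1,\dots,N\}^p}g_I\s_I,
\qquad \s_I=\s_{i_1}\cdots\s_{i_p},
\end{equation}
where $g=(g_I)$ is a standard Gaussian vector. Its covariance is $N\xi(R(\s,\tau))$, with $\xi(r)=\sum_pc_p^2r^p$. The model is called even, or odd, if the function $\xi$ is. For $0<\beta<\infty$ set
\begin{equation}\label{Y}
Z=\sum_{\s}e^{\beta H(\s)},\qquad G(\s)=Z^{-1}e^{\beta H(\s)},\qquad Y=\beta^{-1}\log Z .
\end{equation}
For $\beta=\infty$, $Y=\max H$ is the ground state energy and $G$ is uniform on the maximisers. We do not divide $Y$ by $N$, and we usually omit the index $N$.

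Thouless, Anderson and Palmer \cite{TAP} proposed to compute the partition function of a spin glass from its dominant states. If there is only one such state, this resembles a Laplace approximation. Gayrard \cite{Gay} develops that point of view for the Sherrington--Kirkpatrick (SK) model in a field, and uses Gaussian comparison to exclude the competitors of Bolthausen's solution of the TAP equations. Her result holds in a large part of the high-temperature region, a region since determined by Lopatto \cite{Lo}.

At low temperature there are many competitors, and the question becomes how they add up. The prediction is that $Z$ is a sum over valleys whose free energies are independent and exponentially distributed \cite{MPV}. For the $p$-spin models with $p\ge3$ the valleys should be orthogonal and should behave like the configurations of the random energy model \cite{De,GM}. Then $Y$, which is of order $N$, would fluctuate only at order one, and the ground state energy would obey the Gumbel law \cite{BM}. Variational formulae of TAP or Parisi type have errors $o(N)$ and do not decide this.

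For the \emph{spherical} pure models this picture was proved by Subag and Zeitouni \cite{SZ} at zero temperature, and the tightness of the free energy by Subag \cite{Su} at very low temperature. Both works rely on second moment computations for critical points. For Ising spins, fluctuations have been determined at high temperature \cite{ALR,BKL}. At low temperature the upper bounds known to us diverge with $N$. Chatterjee \cite{Cha} obtained $\Var Y=O(N/\log N)$ for $\beta<\infty$, and Chen, Handschy and Lerman \cite{CHL} obtained $o(N)$ for the ground state of even models. An obstacle is that the Ising models are expected to have full replica symmetry breaking below Gardner's temperature \cite{Gar}, where moment computations do not even give the leading order of $Y$.

Our first result is the optimal bound.

\begin{theorem}\label{T1}
Assume either that $c_2=0$ and $0<\beta\le\infty$, or that $0<\beta<\infty$ and $2\beta^2c_2^2<1$. Then
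\[
\sup_N\Var Y<\infty .
\]
\end{theorem}

In our normalisation, $2\beta^2c_2^2<1$ says that the SK component, taken alone, is in its high-temperature phase. The other components may be arbitrarily strong.

The next two theorems give the limit laws. Call $\s$ an \emph{$\eta$-summit} if $H(\s)\ge H(\tau)$ whenever $|R(\s,\tau)|>\eta$. Let $\gamma_{\rm E}$ be Euler's constant.

\begin{theorem}\label{T2}
Let $c_2=0$ and $\beta=\infty$. Then $\lambda_N=\pi/\sqrt{6\Var Y}$ stays bounded away from $0$ and $\infty$ as $N\to\infty$. With $u_N=\E Y-\gamma_{\rm E}/\lambda_N$,
\[
\lim_{N\to\infty}\P\bigl(\lambda_N(\max H-u_N)\le x\bigr)=\exp(-e^{-x}),\qquad x\in\R .
\]
Moreover, for all small enough $\eta>0$, the set $\{\lambda_N(H(\s)-u_N):\s\text{ is an $\eta$-summit}\}$ converges in law to the Poisson process of intensity $e^{-x}dx$.
\end{theorem}

For $0<m\le1$ let $\mathcal S_m$ be the positive stable variable with $\E e^{-u\mathcal S_m}=e^{-u^m}$. In particular $\mathcal S_1=1$.

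\begin{theorem}\label{T3}
Let $c_2=0$ and $\beta<\infty$. Let $\eta>0$ be small enough and set $m_N=\E\, G^{\otimes2}(|R|\le\eta)$. Then $\liminf m_N>0$. Along any subsequence on which $m_N\to m$,
\[
\log Z-\E\log Z\ \Longrightarrow\ \log\mathcal S_m-\E\log\mathcal S_m,
\qquad
\Var\log Z\to\frac{\pi^2}{6}\Bigl(\frac1{m^2}-1\Bigr).
\]
If the model is even, the whole sequence converges and $m=\mu_\beta(\{0\})$, where $\mu_\beta$ is the Parisi measure.
\end{theorem}

The last sentence uses the theorem of Aronow and Lopatto \cite{AL} that, in even models without field, the law of $|R|$ under $\E\,G^{\otimes2}$ converges weakly to $\mu_\beta$. Nothing else in the paper depends on the Parisi theory.

\subsection{Structure of the proofs}

Let $g'$ be an independent copy of $g$, with Hamiltonian $H'$. For $t\in[0,1]$ put $g^t=tg+\sqrt{1-t^2}\,g'$, and let $H^t,G^t,Y^t$ be the corresponding objects. We write $\P_t$ and $\E_t$ for the joint law of $(g,g')$ and of conditionally independent samples $\s$ from $G$ and $\tau$ from $G^t$. Under this law $R$ stands for $R(\s,\tau)$. As in \cite{Cha}, we start from the identity
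\begin{equation}\label{var}
\Var Y=N\int_0^1\E_t\,\xi(R)\,dt .
\end{equation}
Theorem \ref{T1} is proved together with the following form of disorder chaos.

\begin{theorem}\label{T4}
Under the assumptions of Theorem \ref{T1} there are $c,C>0$ such that
\[
\E_tR^2\le Ce^{-cN(1-t)}+C/N\qquad\text{for all $N$ and all $t\in[0,1]$.}
\]
\end{theorem}

The law of $g$ given $\s$ has a log-concave density with respect to the Gaussian measure. An inequality of Harg\'e then bounds the landscape seen from $\s$ by an unconditioned landscape plus a drift, which is of order $N|R|^3$ if $c_2=0$. This compares the model with itself, so no estimate of $\E Y$ is needed. It controls the small overlaps and shows that they are separated from the large ones by a gap. Thanks to the gap, the probability of a large overlap satisfies a doubling inequality in the variable $\log(1/t)$. This inequality carries an easy bound for small $t$ down to the scale $1-t\asymp1/N$.

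For the limit laws we show that the relevant configurations split into orthogonal valleys. Resampling a fraction $s/N$ of the disorder moves the valleys independently, and for large $s$ it decorrelates $Y$. Hence the heights of the valleys are asymptotically Poisson. The tail of the intensity is log-convex by Ehrhard's inequality and log-concave by Pr\'ekopa's theorem. It is therefore exponential.

Several of these ideas have precedents. Viewing the landscape from a Gibbs sample is the construction of Franz and Parisi \cite{FP}. Overlap gaps for even pure models were proved in \cite{CGPR} by Guerra's interpolation. The doubling inequality is a localised form of the log-convexity used in \cite{Cha}, and a related dyadic argument appears in \cite{HS}. Invariance under a small perturbation of the disorder is also the route to the Poisson limit in \cite{SZ}, where the isolated critical points move by Gaussian increments. No such description of a single valley is available here, and the two convexity properties take its place.

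\subsection{Comments on the assumptions and on the constants}

Some restriction on the field and on $c_2$ is necessary. With a field the variance is of order $N$ \cite{CDP}. For the SK model at low temperature it is shown in \cite{OAI} to be of order $N^{1/3}$.

We do not prove that $\lambda_N$ converges, nor that $m_N$ converges when the model is not even. In these cases the theorems determine the limit law up to one parameter, which is an explicit finite-volume quantity. We give no expansion of $\E Y$.

Section \ref{S2} sets up the comparison. Theorems \ref{T1} and \ref{T4} are proved in Section \ref{S3}. The valleys are constructed in Section \ref{S4}, and Section \ref{S5} derives the limit laws.

\section{Preparatory tools: conditioning on a sample}\label{S2}

\subsection{Notation and Gaussian inequalities}

For $f:\Sigma_N\to\R$ and $A\subset\Sigma_N$ set
\[
L(f;A)=\beta^{-1}\log\sum_{\tau\in A}e^{\beta f(\tau)},\qquad L(f)=L(f;\Sigma_N),
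\]
read as a maximum if $\beta=\infty$. In Sections \ref{S2}--\ref{S4} we distinguish two cases. At \emph{positive temperature}, $\beta<\infty$ is fixed and $2\beta^2c_2^2<1$. At \emph{zero temperature}, $c_2=0$ and $\beta\in[N^2,\infty]$ may depend on $N$. In the latter case $L$ differs from the maximum by at most $1/N$, and we set $\beta c_2^2=0$. Constants $c,C$ never depend on $N$ or $t$, nor on $\beta$ at zero temperature. We always take $N$ large.

The map $g\mapsto L(H+f;A)$ is convex and $\sqrt N$-Lipschitz. In particular
\[
v:=(\Var Y)^{1/2}\le\sqrt N .
\]
We use without comment that $\E\max H\le2N$, that $|\xi(r)|\le r^2$, and that
\begin{equation}\label{tri}
|R(\s,\rho)-R(\tau,\rho)|\le1-R(\s,\tau).
\end{equation}
By Jensen's inequality on $A$, and since $-x\log x\le1$,
\begin{equation}\label{jen}
\sum_{\tau\in A}G^t(\tau)f(\tau)\le\bigl(L(H^t+f;A)-Y^t\bigr)_++\beta^{-1}.
\end{equation}

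We use Gaussian concentration, Sudakov's minoration and the Sudakov--Fernique inequality \cite{AT}. The interpolation proof of the latter applies to $L$ as well as to the maximum. We also use Pr\'ekopa's theorem \cite{Pr}, which says that marginals of log-concave functions are log-concave, and the following three facts. Here $\Phi$ is the standard normal distribution function.

\smallskip\noindent
(G1) For Lipschitz $f_1,f_2$, $\ \Cov(f_1(g),f_2(g^t))=\int_0^t\E[\nabla f_1(g)\cdot\nabla f_2(g^u)]\,du$; see \cite{Cha}. This gives \eqref{var}.

\smallskip\noindent
(G2) (Harg\'e \cite{Ha}.) If the law of $X$ has a log-concave density with respect to the law of $g$, then $\E\Psi(X-\E X)\le\E\Psi(g)$ for every convex $\Psi$.

\smallskip\noindent
(G3) (Ehrhard \cite{Eh}.) If $\Psi$ is convex, then $x\mapsto\Phi^{-1}(\P(\Psi(g)\le x))$ is concave. Also, by the Neyman--Pearson lemma, translating a Borel set $A$ by $z$ changes $\Phi^{-1}(\P(g\in A))$ by at most $\|z\|_2$.

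\subsection{The landscape seen from a sample}

For $\rho\in\Sigma_N$ the gauge transformation $g_I\mapsto\rho_Ig_I$ preserves the law of $g$. Hence $\s$ is uniform under $\P_t$. Let $a^\s=\E_t[g\mid\s]$, and let $D(\s,\cdot)$ be the function \eqref{H} with $a^\s$ in place of $g$.

\begin{lemma}\label{Lcomp}
For every $\s$, every $t$ and every convex $\Psi$,
\begin{equation}\label{comp}
\E_t[\Psi(g^t)\mid\s]\le\E\Psi(g+ta^\s).
\end{equation}
Moreover, with $R=R(\s,\tau)$,
\begin{equation}\label{drift}
|D(\s,\tau)|\le\beta c_2^2NR^2+C\bigl(N|R|^3+\sqrt N|R|+1\bigr).
\end{equation}
If the model is odd and $R\le0$, then $D(\s,\tau)\le C\sqrt N$.
\end{lemma}

\begin{proof}
Given $\s$, the pair $(g,g')$ has density $2^NG(\s)$ with respect to the Gaussian measure. For $\beta<\infty$ this density is log-concave, because $H(\s)$ is linear and $\log Z$ is convex in $g$. For $\beta=\infty$ it is almost everywhere a multiple of the indicator of a convex cone. So \eqref{comp} follows from (G2).

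By gauge and permutation symmetry $a^\s_I=\alpha_I\s_I$, where $\alpha_I$ depends only on the length $p$ of $I$ and on the pattern of equalities among its entries. Gaussian integration by parts gives
\begin{equation}\label{alpha}
\alpha_I=\beta c_pN^{-(p-1)/2}\,\E\Bigl[1-\Bigl(\sum_\rho G(\rho)\rho_I\Bigr)^2\Bigr]\ge0 ,
\end{equation}
and the case $\beta=\infty$ is the limit of this expression. Since the density is at most $2^N$, Jensen's inequality gives $e^{z\cdot a^\s}\le2^Ne^{\|z\|_2^2/2}$ for all $z$. Taking $z=a^\s$,
\begin{equation}\label{ent}
\sum_I\alpha_I^2\le2N\log2 .
\end{equation}

Consider a pattern with $j$ distinct entries, of which $k$ have odd multiplicity. It contains of order $N^j$ tuples, so $\alpha_I\le CN^{(1-j)/2}$. Put $\omega=|R|+N^{-1/2}$. By Newton's identities, the sum of $\s_J\tau_J$ over all $k$-tuples $J$ of distinct sites equals $(NR)^k$ plus a fixed linear combination of terms $(NR)^iN^l$ with $l\ge1$ and $i+2l\le k$. It is thus $O(N^k\omega^k)$, and the pattern contributes
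\[
O\bigl(N^{1-(p-j)/2}\omega^k\bigr)
\]
to $D$. Patterns with $k=0$ contribute nothing, by \eqref{alpha}. The other patterns with $j<p$ contribute $O(\sqrt N\omega)$. Those with $j=p\ge3$ contribute $O(N\omega^3)$. The pattern $j=p=2$ contributes at most $\beta c_2^2(NR^2+1)$ in absolute value, by \eqref{alpha}. This proves \eqref{drift}. Finally, a pattern with $j=p$ contributes a nonnegative multiple of $R^p$, up to $O(1)$. This gives the last claim.
\end{proof}

\subsection{Stability under a weak Curie--Weiss interaction}

To absorb the drift at zero temperature we need to know that there are few near-maximisers. For $S\subset\Sigma_N$ and $x>0$ set
\[
w(S)=N^{-1/2}\,\E'\max_SH',\qquad S_x=\{\s:H(\s)\ge\max H-x\},
\]
where $\E'$ integrates over $g'$ only.

\begin{lemma}\label{Lwidth}
{\rm(i)} Let $\beta=\infty$. For each $x>0$ there is a random variable $\Delta_x\ge0$ with $\E\Delta_x^2\le9v^2$ such that $w(S_x)\le2\sqrt x+\Delta_x/\sqrt x$.

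{\rm(ii)} If $z$ is a standard Gaussian vector in $\R^N$, then for every $S$,
\[
N^{-1/2}\,\E\max_{\tau\in S}|z\cdot\tau|\le C(1+w(S)).
\]
\end{lemma}

\begin{proof}
(i) For $x>N$ take $\Delta_x=0$. For $x\le N$ let $Y_x=\max(H+\sqrt{x/N}H')$. It has the law of $\sqrt{1+x/N}\,Y$, so $\E Y_x\le\E Y+x$. Restricting the maximum to $S_x$ gives $\E'Y_x\ge Y-x+\sqrt x\,w(S_x)$. The claim follows with $\Delta_x=|\E'Y_x-\E Y_x|+|Y-\E Y|$.

(ii) Take a maximal family $\s^1,\dots,\s^K$ in $S$ with pairwise overlaps in $[-\frac12,\frac12]$. By Sudakov's minoration, $\sqrt{\log K}\le Cw(S)$. The $2K$ sets $\{\tau\in S:\pm R(\s^k,\tau)>\frac12\}$ cover $S$. Within each of them overlaps are nonnegative by \eqref{tri}, so that $1-R\le1-\xi(R)$. By Sudakov--Fernique, the expected maximum of $\pm z\cdot\tau/\sqrt N$ on each set is at most $w(S)$. By Gaussian concentration, taking the largest of these $4K$ maxima adds at most $\sqrt{2\log4K}$.
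\end{proof}

\begin{lemma}\label{LCW}
There is a constant $\kappa>\beta c_2^2$ such that, for every fixed $\s$, the variable $Y^+=L(H+\kappa NR(\s,\cdot)^2)$ satisfies $\E(Y^+-Y)\le C(1+v)$.
\end{lemma}

\begin{proof}
At positive temperature take $\beta c_2^2<\kappa<1/(2\beta)$. Since $\E G$ is uniform, Jensen's inequality bounds $\beta\E(Y^+-Y)$ by
\[
\log\Bigl(2^{-N}\sum_\tau e^{\beta\kappa NR(\s,\tau)^2}\Bigr)\le-\tfrac12\log(1-2\beta\kappa).
\]

At zero temperature we may assume $\beta=\infty$. By gauge symmetry $\E Y^+$ does not depend on $\s$, so we may take $\s_i=\operatorname{sign}z_i$, with $z$ standard Gaussian and independent of $g$. Now $Y^+$ is convex in $\s\in\R^N$, and $\E[z\mid\s]=\sqrt{2/\pi}\,\s$. Therefore
\[
\E Y^+\le\E\max_\tau\bigl(H(\tau)+2\kappa(z\cdot\tau)^2/N\bigr).
\]
Let $x_k=2^k(1+v)$ for $k\ge0$. By Lemma \ref{Lwidth} and concentration in $z$,
\[
\max_{\tau\in S_{x_k}}(z\cdot\tau)^2/N\le C_0\bigl(x_k+\Delta_{x_k}^2/x_k+\zeta_k^2\bigr),
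\]
where $\zeta_k\ge0$ and $\P(\zeta_k>u)\le e^{-u^2/2}$. For $k\ge1$ we have $H\le Y-x_k/2$ outside $S_{x_{k-1}}$. With $\kappa=1/(8C_0)$ we obtain
\[
\E(Y^+-Y)\le x_0+\sum_{k\ge0}\frac{9v^2}{x_k}+\sum_{k\ge0}\E(\zeta_k^2-x_k)_+\le C(1+v).\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T4}}\label{S3}

\subsection{Small overlaps}

\begin{proposition}\label{Psmall}
For all small enough $\eta>0$ there is $t_0\in(0,1/e)$ such that the following holds, uniformly in $t\in[0,1]$.

{\rm(i)} $N\,\E_t[R^2;|R|\le3\eta]\le C(1+v)$.

{\rm(ii)} Let $0<\eta'\le\eta$, and let $B$ be one of the sets
\[
\{\eta'\le|r|\le3\eta\};\qquad\{r\le-\eta'\},\ \text{if the model is odd};\qquad\{|r|\ge\eta\},\ \text{if }t\le t_0 .
\]
There is $c=c(\eta')>0$ such that
\[
\P_t\bigl(L(H^t;R(\s,\cdot)\in B)\ge Y^t-cN\bigr)\le e^{-cN}
\qquad\text{and}\qquad
\P_t(R\in B)\le e^{-cN}.
\]
\end{proposition}

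\begin{proof}
Let $\delta=(\kappa-\beta c_2^2)/2$. Suppose that a set $B\subset[-1,1]$ and a number $d\ge0$ satisfy
\begin{equation}\label{d}
tD(\s,\tau)\le(\kappa-\delta)NR^2+d\qquad\text{whenever }R\in B .
\end{equation}
Put $Y^*=L(H^t+\delta NR(\s,\cdot)^2;R(\s,\cdot)\in B)$. By \eqref{comp}, for every convex nondecreasing $\varphi$,
\begin{equation}\label{star}
\E_t\varphi(Y^*)\le\E\varphi(Y^++d).
\end{equation}

(i) By \eqref{drift}, if $\eta$ is small then \eqref{d} holds for $B=[-3\eta,3\eta]$ with $d=C$. We use \eqref{jen}, then \eqref{star}, and then $Y^+\ge Y$:
\begin{align*}
\delta N\,\E_t[R^2;|R|\le3\eta]
&\le\E_t(Y^*-\E Y)_++\E(\E Y-Y^t)_++\beta^{-1}\\
&\le\E(Y^+-Y)+2v+C .
\end{align*}
Lemma \ref{LCW} gives the claim.

(ii) By Lemma \ref{Lcomp}, \eqref{d} holds for the three sets with $d=C$, $d=C\sqrt N$ and $d=CtN$, respectively. In the third case we may take $\eta'=\eta$, and we choose $t_0$ with $Ct_0\le\delta\eta^2/4$. In all cases $d\le\delta\eta'^2N/4$ for large $N$.

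By Lemma \ref{LCW}, $\E Y^+\le\E Y+C\sqrt N$. Apply \eqref{star} to exponential functions, and use Gaussian concentration for $Y^+$ and for $Y^t$. This shows that $Y^*\le Y^t+\delta\eta'^2N/2$ outside an event of probability $e^{-cN}$. Since $L(H^t;R(\s,\cdot)\in B)\le Y^*-\delta\eta'^2N$, the first bound follows. It implies the second, with a smaller $c$.
\end{proof}

Such an $\eta$ is fixed from now on.

\subsection{Large overlaps}

\begin{proposition}\label{Plarge}
For all $t\in[0,1]$, $\ \P_t(|R|>\eta)\le Ce^{-cN(1-t)}$.
\end{proposition}

\begin{proof}
Write $\psi(s)=\P_t(|R|>\eta)$ for $t=e^{-s}$. Given $(g,\s)$, let $(g^1,\tau^1)$ and $(g^2,\tau^2)$ be independent copies of $(g^t,\tau)$. The vectors $g^1$ and $g^2$ have correlation $t^2$. Hence $R(\tau^1,\tau^2)$ has the law of $R$ under $\P_{t^2}$.

Condition on $(g,\s)$. Let $A=\{\tau:|R(\s,\tau)|>\eta\}$ and let $q$ be the probability that $\tau^1\in A$. Let $\Xi$ be the expectation of the matrix $N^{-1}\tau^1(\tau^1)^{\mathsf T}\mathbf 1_A(\tau^1)$. Then
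\[
\E\bigl[R(\tau^1,\tau^2)^2;\ \tau^1,\tau^2\in A\bigm|g,\s\bigr]=\operatorname{Tr}\Xi^2\ge\bigl(N^{-1}\s^{\mathsf T}\Xi\s\bigr)^2\ge\eta^4q^2 .
\]
Pairs with $|R(\tau^1,\tau^2)|\le\eta^2/2$ contribute at most $\eta^4q^2/4$ to the left-hand side. So $|R(\tau^1,\tau^2)|>\eta^2/2$ with conditional probability at least $\frac34\eta^4q^2$.

By Proposition \ref{Psmall}(ii), this overlap has modulus in $[\eta^2/2,\eta]$ with probability at most $e^{-cN}$. Averaging over $(g,\s)$ we get the doubling inequality
\[
\tfrac34\eta^4\psi(s)^2\le\psi(2s)+e^{-cN}.
\]
Thus $b(s)=\frac38\eta^4\max\{\psi(s),e^{-cN}\}$ satisfies $b(s)^2\le b(2s)$. Put $s_0=\log(1/t_0)$. The third case of Proposition \ref{Psmall}(ii) gives $b(s)\le e^{-cN}$ for $s\ge s_0$. For $0<s<s_0$ choose $J$ with $s_0\le2^Js<2s_0$. Then
\[
b(s)\le b(2^Js)^{2^{-J}}\le e^{-cNs/(2s_0)}.
\]
Since $1-t\le\min(s,1)$, the proposition follows.
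\end{proof}

\subsection{Conclusion of the proofs}

The two propositions give
\[
\E_tR^2\le Ce^{-cN(1-t)}+C(1+v)/N .
\]
Inserted in \eqref{var}, this yields $v^2\le C(1+v)$. Hence $v\le C$, and Theorems \ref{T1} and \ref{T4} are proved. \qed

\medskip
In the rest of the paper $c_2=0$, so that $|\xi(r)|\le|r|^3$. By Proposition \ref{Psmall}, for every $\eta'>0$,
\[
N\E_t[|R|^3;|R|\le\eta]\le C\eta'+Ne^{-c(\eta')N}.
\]
The left-hand side therefore tends to zero, uniformly in $t$. Let $\varphi$ be $1$-Lipschitz and $t=1-s/N$. By (G1) and Proposition \ref{Plarge},
\begin{equation}\label{mix}
\Var\bigl(\E[\varphi(Y^t)\mid g]\bigr)=\Cov\bigl(\varphi(Y),\varphi(Y^{t^2})\bigr)
\le N\int_0^{t^2}\E_u|\xi(R)|\,du\le Ce^{-cs}+o(1).
\end{equation}

\section{Construction of the valleys}\label{S4}

Fix $p\ge3$ with $c_p>0$, and take $p$ even unless the model is odd. Write $\s\sim\tau$ if $|R(\s,\tau)|>\eta$. We say that a family of configurations is \emph{$\eta'$-clustered} if $\sim$ is an equivalence relation on it, equivalent pairs satisfy $R^p>\eta^p$, and the other pairs satisfy $|R|\le\eta'$. The equivalence classes are the \emph{valleys}.

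\begin{proposition}\label{Pval}
Let $\eta'>0$. The following families are $\eta'$-clustered with probability tending to one:

{\rm(i)} for fixed $\beta<\infty$ and $K$, a family of $K$ independent samples from $G$;

{\rm(ii)} for fixed $x$, the set $S_x$.
\end{proposition}

The main point is transitivity. Suppose that a configuration $\tau'$ is correlated with two orthogonal configurations $\s$ and $\tau$. Then it competes with them, and this should bias the mixed components of the disorder in the directions $\s$ and $\tau$. The next lemma shows that there is no such bias.

\begin{lemma}\label{Lpress}
Assume $\beta\le2N^2$, at positive or zero temperature. Let $\s,\s'$ be samples from $G$ and $\tau,\tau'$ samples from $G^t$, all conditionally independent. Then, uniformly in $t$,
\[
\beta\,\E\bigl[R(\tau,\tau')^2;\ \tau\not\sim\s,\ \tau'\sim\s\bigr]\to0 .
\]
\end{lemma}

\begin{proof}
Fix $0<\eta'\le\eta/2$. In this proof $C$ does not depend on $\eta'$. Put $r=R(\s,\tau)$ and $\chi=\mathbf 1\{|r|\le\eta'\}$, and define
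\[
U(\s,\tau)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p}g^t_{i_1\dots i_p}\tau_{i_1}\tau_{i_2}\s_{i_3}\cdots\s_{i_p}.
\]
For fixed configurations,
\begin{equation}\label{covU}
\Cov\bigl(U(\s,\tau),H^t(\rho)\bigr)=c_pNR(\tau,\rho)^2R(\s,\rho)^{p-2}.
\end{equation}
The covariance with $H(\rho)$ is $t$ times this.

\smallskip\noindent\emph{Step 1: $\E[\chi U(\s,\tau)]\ge-C\eta'N-o(N)$.}
Let $A=\{|R(\s,\cdot)|\le\eta'\}$ and $Y^*=L(H^t-\eta'U(\s,\cdot);A)$. First let $\s$ be deterministic. Take two points of $A$ with mutual overlap $u$, and with overlaps $r_1,r_2$ with $\s$. The increment of $H^t-\eta'U$ between them has variance
\[
2N\Bigl[1-\xi(u)+\bigl(\eta'^2-\eta'c_p(r_1^{p-2}+r_2^{p-2})\bigr)(1-u^2)\Bigr]\le2N(1+3\eta'^2)(1-\xi(u)).
\]
By Sudakov--Fernique, $\E Y^*\le\E Y+C\eta'^2N$. The standard deviation of $Y^*$ is at most $2\sqrt N$.

Now let $\s$ be the sample. Replacing $g^t$ by $a^\s$ in $U$ gives a quadratic form in $(\s_i\tau_i)_i$. Its diagonal entries are all equal, and so are its off-diagonal entries. By \eqref{ent} and Cauchy--Schwarz it is $O(Nr^2+\sqrt N)$. Together with \eqref{drift}, this shows that the shift by $ta^\s$ in \eqref{comp} changes $Y^*$ by at most $C\eta'^3N+C\sqrt N$. Hence $\E_t(Y^*-\E Y)_+\le C\eta'^2N+C\sqrt N$. The claim follows from \eqref{jen} with $f=-\eta'U$.

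\smallskip\noindent\emph{Step 2.}
By Gaussian integration by parts and \eqref{covU}, $\E[\chi U]/(c_pN)=T_1+tT_2$, where
\begin{align*}
T_1&=\beta\,\E\,\chi\bigl[r^{p-2}-R(\tau,\tau')^2R(\s,\tau')^{p-2}\bigr],\\
T_2&=\beta\,\E\,\chi\bigl[r^{2}-R(\s,\s')^{p-2}R(\s',\tau)^{2}\bigr].
\end{align*}
Integration by parts also gives $\beta\E[1-\xi(R(\s,\s'))]=\E H(\s)/N\le2$. With our choice of $p$, both $1-u^2$ and $1-u^{p-2}$ are at most $p(1-\xi(u))$ on $[-1,1]$. Therefore
\begin{equation}\label{energy}
\beta\,\E[1-R(\s,\s')^k]\le C\qquad\text{for }k\in\{2,p-2\},
\end{equation}
and the same holds for $\tau,\tau'$.

Split $T_1$ according to the value of $|R(\s,\tau')|$.
\begin{itemize}
\item On $\{|R(\s,\tau')|\le\eta'\}$, exchange $\tau$ and $\tau'$ in the second term. The bracket becomes $r^{p-2}(1-R(\tau,\tau')^2)$. By \eqref{energy} this part is at most $C\eta'$.
\item The event $\{\eta'<|R(\s,\tau')|\le\eta\}$ is exponentially unlikely by Proposition \ref{Psmall}(ii). In odd models, so is the event that some overlap is below $-\eta'$. As $\beta\le2N^2$, we may discard both at a cost $o(1)$.
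\item On $\{\chi=1,\ \tau'\sim\s\}$ we have $1-|R(\tau,\tau')|\ge\eta/2$, by \eqref{tri}. By \eqref{energy} this event has probability at most $C/\beta$. The term $r^{p-2}$ thus contributes at most $C\eta'$. In the other term, $R(\s,\tau')^{p-2}\ge\eta^{p-2}$.
\end{itemize}
We conclude that
\[
T_1\le C\eta'-\eta^{p-2}\beta\,\E\bigl[\chi R(\tau,\tau')^2;\ \tau'\sim\s\bigr]+o(1).
\]
The same splitting, according to $|R(\s',\tau)|$, gives $T_2\le C\eta'+o(1)$. Here in the third part we use that $R(\s,\s')^{p-2}\ge-\eta'$ outside the discarded events. Comparing with Step 1,
\[
\beta\,\E\bigl[\chi R(\tau,\tau')^2;\ \tau'\sim\s\bigr]\le C\eta'+o(1).
\]
By Proposition \ref{Psmall}(ii) we may replace $\chi$ by $\mathbf 1\{\tau\not\sim\s\}$. It remains to let $\eta'\to0$.
\end{proof}

Part (i) of Proposition \ref{Pval} follows from this lemma and Proposition \ref{Psmall}(ii), both with $t=1$.

For part (ii) we have to reach arbitrary points of $S_x$ by Gibbs samples. Let $y=H'/\sqrt N$, and let $\Gamma[f]$ be the Gibbs measure of $H+f$ at inverse temperature $N^2$. Since $H+y$ has the law of $\sqrt{1+1/N}\,H$, the zero temperature estimates apply to $\Gamma[y]$.

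\begin{lemma}\label{Lsteer}
Given $x,\e,\delta>0$ there are $b,c>0$ with the following property. Let $\tau_0,\tau_1\in S_x$ be measurable functions of $g$, and for $\theta\in[0,1]$ put
\[
f_\theta=(1-\theta)R(\tau_0,\cdot)^p+\theta R(\tau_1,\cdot)^p .
\]
There is an event $\mathcal E$ of probability at least $1-\e$ such that, for all $\theta$:

{\rm(a)} $\E[\Psi(y)\mid g]\ge c\,\E[\Psi(y+bf_\theta);\mathcal E\mid g]$ for every $\Psi\ge0$, which may depend on $g$;

{\rm(b)} on $\mathcal E$, the measure $\Gamma[y+bf_\theta]$ gives mass at least $1-e^{-N}$ to the set
\[
\bigl\{\rho:\ f_\theta(\rho)\ge\max\{f_\theta(\tau_0),f_\theta(\tau_1)\}-\delta\bigr\}.
\]
\end{lemma}

\begin{proof}
Let $y_p$ be the $p$-spin component of $y$, normalised to have covariance $R^p$. The variable $W=\max(H+y)-\max H$ has mean at most $1$. It is bounded below by a standard Gaussian variable, namely the value of $y$ at a maximiser of $H$. Hence $\E|W|\le C$. Let $\mathcal E$ be the event that $W$, $|y(\tau_i)|$ and $|y_p(\tau_i)|$, $i=0,1$, are all at most $B$, where $B$ is a large constant. Set $b=(2B+x+1)/\delta$.

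Given $g$, the function $bf_\theta$ is the covariance of $y$ with $bc_p^{-1}((1-\theta)y_p(\tau_0)+\theta y_p(\tau_1))$. This variable has bounded variance and is bounded on $\mathcal E$. So (a) follows from the Cameron--Martin formula.

On $\mathcal E$, if $H+y+bf_\theta$ is within $1$ of its maximum at $\rho$, then
\[
B+bf_\theta(\rho)\ge-x-B+bf_\theta(\tau_i)-1,\qquad i=0,1 .
\]
All other configurations have total mass at most $2^Ne^{-N^2}$. This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pval}(ii)]
We may assume $\eta'\le\eta/2$.

\smallskip\noindent\emph{Step 1: the gap.}
Suppose that, along a subsequence and with probability at least $2\e$, $S_x$ contains two points $\tau_0,\rho$ whose overlap has modulus in $(\eta',2\eta]$, or, in an odd model, is below $-\eta'$. Apply Lemma \ref{Lsteer} with $\tau_1=\tau_0$ and $\delta=\eta'/2$. With probability bounded below, a sample $\s$ from $\Gamma[y]$ then satisfies $R(\s,\tau_0)^p\ge1-\delta$.

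By \eqref{tri}, $R(\s,\rho)$ lies in one of the first two sets of Proposition \ref{Psmall}(ii), with $\eta'/2$ in place of $\eta'$. But $H(\rho)\ge\max H-x$. This contradicts that proposition, applied to the correlated pair formed by $(H+y)/\sqrt{1+1/N}$ and $H$.

\smallskip\noindent\emph{Step 2: transitivity.}
Suppose that transitivity fails on $S_x$ with a probability that does not tend to zero. By Step 1, along a subsequence and with probability at least $3\e$, there are $\s_0,\tau_0,\tau_1\in S_x$ with
\[
|R(\s_0,\tau_0)|\le\eta/2,\qquad|R(\s_0,\tau_1)|>2\eta,\qquad R(\tau_0,\tau_1)^p\ge\eta^p .
\]
Let $y^1,y^2$ be independent copies of $y$, and let $\delta=\eta^p/8$. Apply Lemma \ref{Lsteer} to $y^1$ with the pair $(\s_0,\s_0)$, and to $y^2$ with the pair $(\tau_0,\tau_1)$. With probability at least $\e$ the triple exists and both events $\mathcal E$ occur. We work on this event.

By (b), a sample $\s$ from $\Gamma[y^1+bR(\s_0,\cdot)^p]$ satisfies $|R(\s,\s_0)|\ge1-\delta$ with probability at least $1-e^{-N}$. Fix such a $\s$. Put $A=\{\rho:\rho\not\sim\s\}$ and $\Gamma_\theta=\Gamma[y^2+bf_\theta]$. By (b) and \eqref{tri},
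\[
\Gamma_0(A)\ge1-e^{-N},\qquad\Gamma_1(A)\le e^{-N}.
\]
Since $|\partial_\theta\Gamma_\theta(A)|\le4bN^2\Gamma_\theta(A)\Gamma_\theta(A^c)$, it follows that
\begin{equation}\label{tie}
\int_0^1N^2\,\Gamma_\theta(A)\Gamma_\theta(A^c)\,d\theta\ge\frac1{5b}.
\end{equation}

Next we check that two points $\tau,\tau'$ of the set in (b) cannot be nearly orthogonal. Write $\hat\rho=(\rho/\sqrt N)^{\otimes p}$ and $h=(1-\theta)\hat\tau_0+\theta\hat\tau_1$, so that $f_\theta(\rho)=h\cdot\hat\rho$. Let $\ell=\max_if_\theta(\tau_i)$. Then $\|h\|_2^2\le\ell$ and $2\ell\ge1+\eta^p$. By Cauchy--Schwarz,
\[
4(\ell-\delta)^2\le\bigl(h\cdot(\hat\tau+\hat\tau')\bigr)^2\le2\ell\bigl(1+R(\tau,\tau')^p\bigr).
\]
Hence $R(\tau,\tau')^2\ge R(\tau,\tau')^p\ge2\ell-1-4\delta\ge\eta^p/2$.

Now let $\s$ be sampled from $\Gamma[y^1]$, and $\tau,\tau'$ from $\Gamma[y^2]$. Apply (a) to both fields, integrate over $\theta$, and use \eqref{tie}. We find that $N^2\,\E[R(\tau,\tau')^2;\tau\not\sim\s,\tau'\sim\s]$ is bounded away from zero. This contradicts Lemma \ref{Lpress} with $\beta=N^2\sqrt{1+1/N}$ and $t=N/(N+1)$.
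\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S5}

In this section $\beta\in(0,\infty]$ is fixed. To treat both theorems at once, let $(\gamma_\s)$ be independent standard Gumbel variables, independent of $g$, and put
\[
X(\s)=H(\s)+\gamma_\s/\beta-\E Y .
\]
Let $\s^*$ be a uniformly chosen maximiser of $X$, and set
\[
M=X(\s^*),\qquad M^\out=\max\{X(\tau):\tau\not\sim\s^*\}.
\]
Given $g$, the point $\s^*$ has law $G$, and $M$ has the law of $Y-\E Y+\gamma/\beta$ with $\gamma$ standard Gumbel. In particular
\begin{equation}\label{varM}
\Var M=\Var Y+\pi^2/(6\beta^2).
\end{equation}

\subsection{Two convexity properties}

\begin{lemma}\label{Lconc}
{\rm(i)} For each $y$, the function $x\mapsto\P(M>x,\,M^\out\le y)$ is log-concave.

{\rm(ii)} The laws of $M$ are tight. Along a convergent subsequence all moments converge, and the limit has a density.
\end{lemma}

\begin{proof}
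By gauge symmetry we may condition on the event that a fixed $\s$ maximises $X$. The vector $(g,\gamma)$ has a log-concave density. The conditions that $\s$ is a maximiser, that $X(\s)>x$, and that $X(\tau)\le y$ for all $\tau\not\sim\s$, define a convex set in the variables $(g,\gamma,x)$. Pr\'ekopa's theorem gives (i). It also shows that $M$ has a log-concave density.

The mean and the variance of $M$ are bounded, by Theorem \ref{T1}. By log-concavity the tails of $M$ are then uniformly exponential. A log-concave density is bounded by a constant over its standard deviation. So it only remains to bound $\Var M$ from below.

For $\beta<\infty$ this follows from \eqref{varM}. For $\beta=\infty$ take $t=1-1/N$. Then
\[
Y^t-Y\ge-Y/N+\sqrt{1-t^2}\,H'(\s^*).
\]
The last term is a centred Gaussian variable of variance at least $1$, independent of $g$. Also $\P(Y\le2N)\to1$. Thus $4\Var Y\ge\E(Y^t-Y)^2\ge c$.
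\end{proof}

\begin{lemma}\label{Lconv}
Let $\mathcal C$ be a nonempty finite family of configurations with $R^p\ge\eta^p$ for all pairs. Let $a:\mathcal C\to\R$ and $\theta>0$, and let $\zeta$ be a random variable independent of $g'$. Put $\e=(c_p\eta^p\theta)^{-1}$. Then the function
\[
T(x)=\P\bigl(L(a+\theta H'/\sqrt N;\mathcal C)+\zeta>x\bigr)
\]
is $\e$-Lipschitz, and for all $x,u$,
\begin{equation}\label{lconv}
T(x)^2\le e^{\e^2u^2}\,T(x-u)\,T(x+u).
\end{equation}
\end{lemma}

\begin{proof}
Both properties are preserved by mixtures of translates, the second by Cauchy--Schwarz. So assume $\zeta=0$. The variable $V=L(a+\theta H'/\sqrt N;\mathcal C)$ is convex in $g'$. Fix $\s\in\mathcal C$. Moving $g'$ along the unit vector $(\s/\sqrt N)^{\otimes p}$ raises every term of $V$ at rate at least $1/\e$. By (G3), the function $b=\Phi^{-1}(1-T)$ is therefore finite, concave and $\e$-Lipschitz.

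The function $\ell=\log(1-\Phi)$ is decreasing, with $\ell''\ge-1$. Writing $b_\pm=b(x\pm u)$, we get
\[
\log T(x)=\ell(b(x))\le\ell\Bigl(\frac{b_-+b_+}2\Bigr)\le\frac{\ell(b_-)+\ell(b_+)}2+\frac{(b_+-b_-)^2}8 .
\]
Since $|b_+-b_-|\le2\e|u|$, this is \eqref{lconv}.
\end{proof}

\subsection{Approximation by independent valleys}

\begin{proposition}\label{Papprox}
There are $\sigma$-fields $\GG=\GG_N$ and finite families $(V_j)$, of $\GG$-measurable size and independent given $\GG$, with the following properties as $N\to\infty$.

{\rm(a)} The functions $T_j(x)=\P(V_j>x\mid\GG)$ satisfy the conclusions of Lemma \ref{Lconv} with a deterministic $\e=\e_N\to0$.

{\rm(b)} For bounded Lipschitz $\varphi$, $\ \E[\varphi(\max_jV_j)\mid\GG]-\E\varphi(M)\to0$ in probability.

{\rm(c)} Let $V_{(1)}\ge V_{(2)}$ be the two largest $V_j$. For each $y$, the bounded Lipschitz distance between the laws of $(V_{(1)}\vee y,V_{(2)}\vee y)$ and $(M\vee y,M^\out\vee y)$ tends to zero. If $\beta=\infty$, the same holds for the $k$ largest $V_j$ and the $k$ largest values of $X$ at $\eta$-summits, for every $k$.
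\end{proposition}

Missing order statistics are taken to be $-\infty$.

\begin{proof}
Fix $s\ge1$. Let $t=1-s/N$ and $\theta^2=N(1-t^2)\in[s,2s]$. Since $H^t$ has the law of $H$, we may define $M$, $M^\out$ and the summits in terms of $H^t$. We first reduce $H^t$ to a clustered family $S$ chosen independently of $g'$.

\smallskip\noindent\emph{The case $\beta=\infty$.}
Let $\GG$ be generated by $g$. Put $S=S_x$ and $a=tH-\E Y$, so that $H^t-\E Y=a+\theta H'/\sqrt N$. We claim that, for fixed $s$ and $y$,
\begin{equation}\label{capture}
\lim_{x\to\infty}\liminf_{N\to\infty}\P\bigl(\{H^t\ge\E Y+y\}\subset S_x\bigr)=1 .
\end{equation}
Indeed, $H=tH^t+\theta H''/\sqrt N$, where $H''$ is a copy of $H$ independent of $H^t$. By Theorem \ref{T1} and Lemma \ref{Lwidth}(i), the width $w$ of the set $\{H^t\ge\E Y+y\}$ is tight. Hence so is the maximum of $|H''|/\sqrt N$ on this set. Since $Y-\E Y$ is tight and $(1-t)\E Y\le2s$, \eqref{capture} follows.

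Suppose that the inclusion in \eqref{capture} holds and that $S$ is clustered. Then the summit heights above $\E Y+y$ are exactly those maxima of $H^t$ over the valleys of $S$ which exceed that level. After centring and truncation at $y$, the two largest of these maxima are $M$ and $M^\out$. Also $w(S)$ is tight, so by Sudakov's minoration the number of valleys is tight.

\smallskip\noindent\emph{The case $\beta<\infty$.}
Let $S$ consist of $K$ samples from $G$, counted with multiplicity. Let $\GG$ be generated by $g$ and $S$, and put
\[
a=Y-\E Y-\beta^{-1}\log K-(1-t)H,\qquad \omega=e^{\beta(H^t-H)}.
\]
The weights $e^{\beta(H^t-\E Y)}$ on $\Sigma_N$ form the measure $e^{\beta(Y-\E Y)}\omega\,G$. The weights $e^{\beta(a+\theta H'/\sqrt N)}$ on $S$ are given by the same expression, with $G$ replaced by the empirical measure of $S$.

For any weights $\nu$, consider the field $\beta^{-1}(\log\nu(\s)+\gamma_\s)$. Its pair $(M,M^\out)$ satisfies, for $x\ge y$,
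\[
\P(M>x,M^\out\le y)=\sum_\s\nu(\s)\int_0^{e^{-\beta x}}\exp\Bigl(-u\,\nu\{\tau\sim\s\}-e^{-\beta y}\nu\{\tau\not\sim\s\}\Bigr)du .
\]
For fixed $s$, the variables $Y-\E Y$ and $\sum_\s G(\s)\omega(\s)^2$ are tight. Apply Chebyshev's inequality given $(g,g')$. It shows that passing to the empirical measure changes this expression, and the total mass of $\nu$, by an amount that tends to zero in probability as $K\to\infty$, uniformly in $N$. These quantities determine the law of $(M\vee y,M^\out\vee y)$.

\smallskip\noindent\emph{Conclusion.}
In both cases, by Proposition \ref{Pval}, $S$ is $\eta'_N$-clustered with probability tending to one, for some $\eta'_N\to0$. On the exceptional event, replace $S$ by one of its points. Let $\mathcal C_j$ be the valleys and put
\[
\widetilde V_j=L(a+\theta H'/\sqrt N;\mathcal C_j)+\gamma_j/\beta ,
\]
with independent standard Gumbel variables $\gamma_j$. These have the joint law of the maxima of $a+\theta H'/\sqrt N+\gamma/\beta$ over the valleys. Let the $V_j$ be independent given $\GG$, with the same conditional marginals as the $\widetilde V_j$.

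For $i\ne j$, the gradients of $\widetilde V_i$ and $\widetilde V_j$ with respect to $g'$ have inner product at most $2s\eta'_N$ in absolute value. By (G1), the conditional characteristic function of $(\widetilde V_j)$ factorises up to $o(1)$. The variables and their number are tight. So the distance between the conditional laws of $(\widetilde V_j)$ and $(V_j)$ tends to zero in probability.

Lemma \ref{Lconv} applies with $\e\le C/\sqrt s$. The error in (c) vanishes when $N\to\infty$ and then $x\to\infty$ or $K\to\infty$. In the same limit, $\E[\varphi(\max_jV_j)\mid\GG]$ approximates
\[
\E[\varphi(Y^t-\E Y+\gamma/\beta)\mid g].
\]
This variable has mean $\E\varphi(M)$, and by \eqref{mix} its variance is at most $C_\varphi e^{-cs}+o(1)$. A diagonal choice, with $s=s_N\to\infty$ slowly enough, completes the proof.
\end{proof}

\subsection{Identification of the limit}

Pass to a subsequence along which $M$ converges in law. By Lemma \ref{Lconc}(ii), the limit has a continuous distribution function $F$. Let $x_0=\inf\{x:F(x)>0\}\ge-\infty$, and let $\Lambda=-\log F$ on $(x_0,\infty)$.

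By (b), $\prod_j(1-T_j(x))\to F(x)$ in probability. By (a), for every $u>0$,
\[
\max_jT_j(x)\le\max_jT_j(x+u)+\e_Nu\le1-F(x+u)+o(1).
\]
Letting $u\to\infty$, we see that $\max_jT_j(x)\to0$ in probability. Hence
\begin{equation}\label{sumT}
\sum_jT_j(x)\to\Lambda(x)\quad\text{in probability, for }x>x_0 .
\end{equation}
By the Poisson limit theorem, $(V_j)$ converges on $(x_0,\infty]$ to the Poisson process whose intensity has tail $\Lambda$.

Let $x-u>y>x_0$ with $u>0$. Summing the square root of \eqref{lconv} over $j$, and using Cauchy--Schwarz and \eqref{sumT}, we get
\[
\Lambda(x)^2\le\Lambda(x-u)\Lambda(x+u).
\]
On the other hand, by (c), $\P(M>x,M^\out\le y)$ converges to the probability that the Poisson process has exactly one point above $y$ and that this point exceeds $x$. This probability equals $\Lambda(x)F(y)$. Lemma \ref{Lconc}(i) therefore gives the opposite inequality, and
\[
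\Lambda(x)^2=\Lambda(x-u)\Lambda(x+u).
\]
Since $F$ is continuous, $\Lambda$ tends to infinity at $x_0$. The last identity then shows that $\Lambda$ is positive on $(x_0,\infty)$ and that $\log\Lambda$ is affine. This forces $x_0=-\infty$, and
\begin{equation}\label{gumbel}
\Lambda(x)=c\,e^{-\lambda x}\qquad\text{for some }c,\lambda\in(0,\infty).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
The bounds on $\lambda_N$ follow from Theorem \ref{T1} and from the proof of Lemma \ref{Lconc}. Along the subsequence, $M=Y-\E Y$ converges with its moments to the Gumbel law given by \eqref{gumbel}. Comparing variances gives $\lambda_N\to\lambda$, and comparing means gives $c=e^{-\gamma_{\rm E}}$. Both limits in the theorem follow along the subsequence, the second by (c). They do not depend on the subsequence, so they hold for the whole sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
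Put $\widetilde Z=Ze^{-\E\log Z}$ and $m=\lambda/\beta>0$. We have $\P(M\le x)=\E\exp(-e^{-\beta x}\widetilde Z)$. So \eqref{gumbel} says that
\[
\E e^{-u\widetilde Z}\to\exp(-cu^m),\qquad u>0 .
\]
Laplace transforms are log-convex, so $m\le1$, and $\widetilde Z$ converges in law to $c^{1/m}\mathcal S_m$. The variables $\log\widetilde Z$ are centred and have bounded variance, so their limit is centred too. By \eqref{varM} and Lemma \ref{Lconc}(ii), $\Var\log Z\to\frac{\pi^2}6(m^{-2}-1)$.

It remains to identify $m$. Let $q=G\{\tau:\tau\not\sim\s^*\}$, so that $\E q=m_N$. Given $g$, the variables $\widetilde Ze^{-\beta X(\s)}$ are independent exponential clocks with rates $G(\s)$. The first clock rings at a time $E_1$. The first clock in $\{\tau\not\sim\s^*\}$ rings at time $E_1+E_2/q$. Here $E_1,E_2$ are standard exponential variables, independent of each other and of $q$. Hence, for $z>0$,
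\[
\P\bigl(e^{\beta(M-M^\out)}>1+z\bigr)=\P(E_2>qzE_1)=\E\,\frac1{1+qz}.
\]
The gap between the two highest points of the limiting Poisson process is exponential with rate $\lambda$. So the left-hand side converges to $(1+z)^{-m}$. The right-hand side is within $z^2$ of $1-m_Nz$. Letting $z\to0$ gives $m_N\to m$.

Every subsequence has a further subsequence to which this argument applies. This proves all claims but the last. If the model is even, the law of $|R|$ converges to $\mu_\beta$ by \cite{AL}. By Proposition \ref{Psmall}(ii), $\mu_\beta$ gives no mass to $(0,3\eta)$. Therefore $m_N\to\mu_\beta(\{0\})$.
\end{proof}

\end{document}
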